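\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calp}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A Nagata type theorem for linear subspaces]{The Nagata type conjecture for linear subspaces of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dumnicki, Harbourne, Szemberg and Tutaj-Gasi\'nska conjectured that the Waldschmidt constant of $s\gg0$ very general disjoint $r$-planes in $\PP^n$ is the largest real root of an explicit polynomial. We prove this conjecture over $\CC$ for every $r$ and all but finitely many $n$. In the same range, the corresponding divisor on the blow up is nef, and the Waldschmidt constant is irrational when $r\geq1$.
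\end{abstract}

\maketitle

\section{Introduction}

Nagata's conjecture on plane curves was recently proved by OpenAI \cite{O1}, together with its analogue for sufficiently many points in any dimension \cite{O2,O3}. Dumnicki, Harbourne, Szemberg and Tutaj-Gasi\'nska \cite{DHST}, extending a proposal of \cite{GHVT} for lines in $\PP^3$, had predicted that points are only the first case of a statement about linear subspaces of any dimension. Here we confirm their prediction for subspaces of every dimension, provided that the codimension is large.

We work over $\CC$. Let $n\geq 2r+1$ and let $J_{n,r,s}$ be the ideal of $s$ very general $r$-planes in $\PP^n$. Its \emph{Waldschmidt constant} $\gamma(J_{n,r,s})$ is the infimum of the ratios $t/m$ such that a nonzero form of degree $t$ vanishes to order $m$ along all the planes. Put
$$P(t,m)=\sum_{j=0}^r\binom nj(t-m)^jm^{n-j},\qquad \Lambda_{n,r,s}(\tau)=\frac{\tau^n-sP(\tau,1)}{n!}.$$
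We use three facts from \cite[Section 2]{DHST}.
\begin{itemize}
\item On the blow up of the planes, with hyperplane class $H$ and exceptional divisor $E$, one has $(\tau H-E)^n=n!\Lambda_{n,r,s}(\tau)$.
\item The polynomial $\Lambda_{n,r,s}$ has a unique root $g_{n,r,s}\geq1$, and is negative on $[1,g_{n,r,s})$.
\item One has $\gamma(J_{n,r,s})\leq g_{n,r,s}$.
\end{itemize}
Conjecture C of \cite{DHST} asserts that
$$\gamma(J_{n,r,s})=g_{n,r,s}\qquad\text{for } s\gg0.$$
We prove this for all $n\geq n_0(r)$. The proof does not cover the finitely many dimensions $2r+1\leq n<n_0(r)$, and the bound $n_0(r)$ that it gives is large.

The natural approach is to specialize the planes into hyperplanes and restrict. It meets two obstacles. The number $g_{n,r,s}$ is irrational and no conditions may be lost, so each hyperplane must receive a fractional number of planes. Also, the planes begin to meet when the ambient dimension drops to $2r$, and then conditions are lost.

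We deal with the first obstacle by colliding groups of planes into weighted tubes. To deal with the second, we stop restricting at a dimension $d$ depending only on $r$. For large $n$, the planes that still meet $\PP^d$ in positive dimension impose a small fraction of the conditions, and they lie on scrolls cut out in low degree. What remains can be accounted for exactly by weighted points with prescribed weights. We obtain such points from the traces of the other planes.

In Section 2 we state the main result, Theorem \ref{thm:main}, and set up the degenerations. Section 3 treats the problem in $\PP^d$. Section 4 carries out the reduction to $\PP^d$ and completes the proof. Two appendices contain a lemma on Newton polygons and a regularity bound.

\section{Degenerations of fat flats}

\begin{theorem}\label{thm:main}
For every $r\geq1$ there is an integer $n_0(r)$ such that, for all $n\geq n_0(r)$ and all $s\geq s_0(n,r)$,
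$$\gamma(J_{n,r,s})=g_{n,r,s}.$$
\end{theorem}

\begin{corollary}\label{cor:main}
Let $r\geq1$, $n\geq n_0(r)$ and $s\gg0$.
\begin{itemize}
\item[(a)] On the blow up of $s$ very general $r$-planes, $\tau H-E$ is nef if and only if it is pseudoeffective, if and only if $\tau\geq g_{n,r,s}$.
\item[(b)] The number $\gamma(J_{n,r,s})$ is an irrational algebraic integer. In particular, the symbolic Rees algebra of $J_{n,r,s}$ is not Noetherian.
\end{itemize}
\end{corollary}

Both are proved in Section 4. Conjectures A and B of \cite{DHST} follow in the same range, since together they are equivalent to Conjecture C.

\begin{remark}
For $r=0$ the equality is due to Evain \cite{Ev} when $s$ is an $n$th power, and to OpenAI for $s\gg0$; see also the accounts of Ito \cite{Ito} and of Laface and Ugaglia \cite{LU}. For $r>0$, equality was found in \cite{DHST} for isolated values of $s$, such as $(n-1)^{n-2}$ lines in $\PP^n$. Lower bounds for lines in $\PP^3$ are given in \cite{DFST}. We know of no pair $(n,r)$ with $r\geq2$ for which Conjecture C had been proved.

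Restriction to hypersurfaces is the Horace method, used for lines in \cite{HH}. Our Lemma \ref{lem:restrict} is in the spirit of its differential version \cite{AH}. Lemma \ref{lem:collide}(b) is a reformulation of the central step of \cite{O2,O3}.
\end{remark}

Let $z_1,\dots,z_e$ be coordinates at a smooth point of a variety $Y$, and let $\kappa_i\geq1$ be rational. The monomial valuation with $v(z_i)=1/\kappa_i$ is a \emph{weighted point of type} $(\kappa_1,\dots,\kappa_e)$. Entries equal to $1$ may be omitted. A function \emph{vanishes to order $m$} there if its value is at least $m$. A weighted point of type $(\kappa)$ is determined by a germ of a smooth curve, and we call it an \emph{arc of length} $\kappa$.

Let $Y$ be projective, $M$ a $\QQ$-Cartier divisor, and $\calp$ a finite set of weighted points with distinct supports. We say that $M-\calp$ is \emph{big} if the space of sections of $mM$ vanishing to order $m$ on $\calp$ grows like $m^e$. We say that a family \emph{degenerates} to $\calp$ if, for every $m$, the flat limit of its ideals of order $m$ is contained in that of $\calp$. By semicontinuity, to prove that $M-\calp$ is not big for very general $\calp$ in an irreducible family, we may specialize or degenerate.

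\begin{lemma}\label{lem:collide}
Let the dots stand for a fixed list of entries.
\begin{itemize}
\item[(a)] Every weighted point of type $(\dots,\kappa+\kappa')$ is a degeneration of pairs of weighted points of types $(\dots,\kappa)$ and $(\dots,\kappa')$.
\item[(b)] If $\kappa,\kappa'\geq3$, every weighted point of type $(\dots,\kappa,\kappa')$ is a degeneration of weighted points of type $(\dots,1,\kappa\kappa')$ with the same support.
\end{itemize}
\end{lemma}

For (a), keep one point fixed and slide the other along the last coordinate axis. Part (b) is proved in Appendix 1.

The next lemma allows two components of a divisor to share a weighted point in any rational proportion.

\begin{lemma}\label{lem:restrict}
Let $\dim Y\geq2$ and $M\sim_\QQ D=\sum c_iY_i$, where $c_i>0$ and $Y$ is smooth at the generic points of the prime divisors $Y_i$. Suppose that each member of $\calp$ is of one of the following kinds.
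\begin{itemize}
\item[(i)] It has type $(1,\dots,1,c,\kappa)$ in coordinates $(z,x,y)$ in which $D=c\dv(x)$. Its \emph{trace} on $\{x=0\}$ is the arc of length $\kappa$ along the $y$-axis.
\item[(ii)] It has type $(c,A+B)$ and is in very general position. We attach to it a point with coordinates $(z,x,y)$ in which $D=c\dv(xy)$, the two branches lying on different components. Its \emph{traces} are the arc of length $A$ along the $x$-axis in $\{y=0\}$ and the arc of length $B$ along the $y$-axis in $\{x=0\}$.
\end{itemize}
Assume that the points of $D$ involved are distinct. If $M-\calp$ is big, then for some $i$ the divisor $M|_{Y_i}$ minus the traces on $Y_i$ is big.
\end{lemma}

\begin{proof}
We may assume that $Y$ is normal. By Kodaira's lemma there are an ample $\QQ$-divisor $L$ and an integer $m$ such that a nonzero section of $m(M-L)$ vanishes to order $m$ on $\calp$. Such a section then exists for every position of the points of kind (ii), even over the field of Puiseux series in $\epsilon$. We place each of them so that its coordinates are
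$$(z,\ xy-\eta,\ x-\eta^{p}),\qquad \eta=\epsilon^{1/c},\quad p=B/(A+B).$$

Write the section as $F=\sum_j\epsilon^jF_j$. For $F_j\neq0$, let $e_j$ be the largest number with $\dv F_j\geq e_jD$. Rescale $F$ so that $\min(j+e_j)=0$. Among the terms attaining this minimum, let $F_*$ have the largest $e_j$, and call that value $e$. The effective divisor $\dv F_*-eD$ is equivalent to $(m-e)M-mL$, so $e<m$. It does not contain some $Y_i$. It suffices to show that its restriction to $Y_i$ vanishes to order $m-e$ on every trace. For kind (i) this is clear, since $F_*$ vanishes to order $m$ at the weighted point.

For kind (ii), suppose that $Y_i=\{y=0\}$; the other case is symmetric. Substitute $y=\eta u/x$. A monomial $\epsilon^jx^\mu y^\nu$ of $F$ has $\mu,\nu\geq-cj$, and becomes $\eta^{cj+\nu}u^\nu x^{\mu-\nu}$. Hence the coefficient of $z^\beta(u-1)^h$ in $F$ is a Laurent series $\sum\phi_lx^l$ with
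$$\operatorname{ord}_\eta\phi_l\geq\max(0,-l).$$
It has a zero of order at least $N=(A+B)(m-|\beta|-h/c)$ at $x=\eta^p$.

Suppose that $N>0$ and that the reduction of this series at $\epsilon=0$ has finite order $l_0$ in $x$. The Newton polygon has a side of slope $-p$ and width at least $N$ to the left of $l_0$. The left end $l_1$ of that side satisfies $-l_1\leq\operatorname{ord}_\eta\phi_{l_1}\leq p(l_0-l_1)$. Therefore
$$l_0\geq(1-p)(l_0-l_1)\geq A(m-|\beta|-h/c).$$
The reduction of $F$ is a polynomial in $u$ of degree $ce$, with leading coefficient $(F_*/(xy)^{ce})|_{y=0}$. Taking $h=ce$ gives the required vanishing.
\end{proof}

We now pass to planes. Let $\varphi:\CC^q\to\operatorname{Hom}(\CC^{r+1},\CC^{n+1})$ be a polynomial map such that $(x,b)\mapsto[\varphi(b)x]$ is an immersion along $\PP^r\times\{0\}$. Its image is a germ of a scroll $S$ along an $r$-plane $Z$. The \emph{tube of type} $(\kappa_1,\dots,\kappa_q)$ defined by $\varphi$ is the monomial valuation with center $Z$ which gives weight $1$ to the equations of $S$ and weight $1/\kappa_l$ to $b_l$. Its \emph{size} is $\prod\kappa_l$. It depends only on a finite jet of $\varphi$, so tubes of a given type form a finite dimensional family.

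Given tubes $o$ with disjoint centers, we blow up their ideals $\mathfrak a_m=\{v\geq m\}$ for a sufficiently divisible $m$. We write $mE_o$ for the exceptional Cartier divisors, and put $E=\sum E_o$.

\begin{lemma}\label{lem:tubes}
Consider disjoint tubes with all entries at least $3$ and integer sizes $K_o$, where $\sum K_o=s$.
\begin{itemize}
\item[(a)] If $\gamma(J_{n,r,s})<\tau$, then $\tau H-E$ is big.
\item[(b)] We have $(tH-\sum m_oE_o)^n=t^n-\sum K_oP(t,m_o)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) There are $t,m$ with $t<\tau m$ such that any $s$ planes lie with multiplicity $m$ on a hypersurface $F=0$ of degree $t$. Take $K_o$ of the planes in the scroll of $o$. Each derivative of $F$ of order $i$, evaluated at $\varphi(b)x$, vanishes to order $m-i$ at the corresponding points of $\CC^q$. By Lemma \ref{lem:collide} we can degenerate these points to an arc of length $K_o$ and then, one entry at a time, to the weighted point of type $(\kappa_1,\dots,\kappa_q)$. Passing to limits, we obtain a nonzero $F$ whose derivatives of order $i$ vanish there to order $m-i$ for all $i$. This says that $F\in\mathfrak a_m$. Thus $\frac tmH-E$ is effective.

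(b) Let $\mathcal N$ be the normal bundle of $S$, restricted to $Z$. The sheaf $\calo/\mathfrak a_m$ has a filtration with one quotient $\operatorname{Sym}^i\mathcal N^*$ for each $i$ and each monomial in $b$ of weight less than $m-i$. To leading order in $(t,m)$, the Euler characteristic of $(\calo/\mathfrak a_m)(t)$ is therefore $K_o$ times its value for the type $(1,\dots,1)$. That type is an ordinary fat plane, and asymptotic Riemann--Roch gives the formula.
\end{proof}

Suppose that we are given general hyperplanes $\Pi=\{h=0\}$, and for each tube an \emph{order} $v(\Pi)\in[0,1]$ on each of them. The tube \emph{conforms} to these orders if
$$h(\varphi(b)x)\in(b_l:\ \kappa_l\leq1/v(\Pi))\qquad\text{whenever } v(\Pi)>0.$$
These are linear conditions on $\varphi$, and they become stronger when an order increases. They make the divisor $\Pi-\sum v_o(\Pi)E_o$ effective. All our tubes have entries at least $3$, so order $1$ means that $S\subset\Pi$.

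Let $Y=\Pi_1\cap\dots\cap\Pi_j$ be the intersection of some of the hyperplanes. We make two assumptions on each tube.
\begin{itemize}
\item Each $\Pi_i$ with $0<v(\Pi_i)<1$ has a coordinate $b_l$ of its own with $\kappa_l=1/v(\Pi_i)$. We say that $\Pi_i$ \emph{uses} $b_l$.
\item The $\Pi_i$ and the other hyperplanes of positive order number at most $n-2(r+q)-1$.
\end{itemize}
Call $\varphi$ \emph{standard} if it is affine linear in $b$ and general subject to the following conditions. If $\Pi_i$ uses $b_l$, then $h_i(\varphi(b)x)=b_l\ell_l(x)$ for a linear form $\ell_l$. All other hyperplanes of positive order contain $S$.

Standard maps conform, and they embed $\PP^r\times\PP^q$ with disjoint images. The divisor $E_o$ is a bundle of weighted projective spaces over $\PP^r$, whose fiber coordinates are the $b_l$ and the equations of $S$. For standard maps, the divisors $\Pi_i-\sum v_o(\Pi_i)E_o$ are given on $E_o$ by independent equations of $S$, by the products $b_l\ell_l$, and by general linear forms on $\PP^r$. So they meet properly on $E_o$, and their intersection cycle is the strict transform of $Y$.

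The same then holds for general conforming tubes. Over the open set where it holds, the strict transforms form a family with irreducible and generically reduced fibers, so semicontinuity applies to bigness on them. By Lemma \ref{lem:tubes}(b), the top self-intersection of $\tau H-E$ on the strict transform is
\begin{equation}\label{eq:V}
V=\tau^{n-j}-\sum_oK_o\Phi_o,\qquad
\Phi_o=\frac{(n-j)!}{n!}\prod_{i=1}^j\big(\partial_t+v_o(\Pi_i)\partial_m\big)P\,\Big|_{(\tau,1)}.
\end{equation}
Let $I=\{i:v_o(\Pi_i)=0\}$. If $|I|>r$, the center of $o$ misses $Y$ and $\Phi_o=0$. Otherwise, as $\tau\to\infty$ with the positive orders bounded away from zero,
\begin{equation}\label{eq:Phi}
\Phi_o=(1+o(1))\binom{n-j}{r-|I|}\tau^{r-|I|}\prod_{i\notin I}v_o(\Pi_i).
\end{equation}
There is no error term when $|I|=r$.

\begin{remark}\label{rem:points}
Suppose that $|I|=r$ and that the tube has positive order only on hyperplanes among the $\Pi_i$. Then it can be chosen to cut out on $Y$ any weighted point whose type consists of the entries of the unused coordinates. Indeed, let the forms $h_i$ with $i\in I$ pull back to $x_1,\dots,x_r$, and take all $\ell_l=x_0$. Then $S\cap Y$ is a germ parametrized by the unused coordinates, and the remaining components of $\varphi$ are unrestricted.
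\end{remark}

\section{Scrolls of small degree}

Fix integers $d\geq2$ and $K\geq3$. A \emph{model} is a subscheme of $\PP^r\times\PP^q$ defined by $p\leq r$ general bilinear forms and by equations $b_l\ell_l(x)=0$ for $l\in U$. Here $U\subsetneq\{1,\dots,q\}$ and the $\ell_l$ are general. We embed it in a linear subspace of $\PP^d$ by bilinear forms. A model is a reduced local complete intersection of dimension
$$\rho=r-p+q-|U|,$$
and its components are smooth.

We equip each model with rational numbers $\kappa_l\in[3,2K]$ and binary forms $f_l(b_0,b_l)$, for $1\leq l\leq q$. Here $f_l=b_l$ for $l\in U$, and $f_l$ is general otherwise. For a disjoint union $\Sigma$ of models, let $mE$ be the exceptional divisor of the ideal
$$\cali_\Sigma^m+(f_1^{m\kappa_1},\dots,f_q^{m\kappa_q}),$$
where $m$ is sufficiently divisible and the $f_l$ are extended locally off $\Sigma$. This is what standard tubes cut out on $Y=\PP^d$ when their centers form a grid on a common scroll.

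\begin{proposition}\label{prop:bins}
Let $\tau$ be a large rational number. Suppose that $\kappa_l\deg f_l\leq\tau/2$ for all models and all $l$, and that $\cali_\Sigma(\tau_0)$ is globally generated for some $\tau_0\leq\tau/(d4^d)$. Put $M=\tau H-E$. There is a finite set of \emph{bins} $\beta$, with rational \emph{capacities} $\mu_\beta\geq\tau/2$, having the following properties.
\begin{itemize}
\item[(a)] We have $\sum\mu_\beta=M^d$. One bin, called \emph{large}, has capacity at least $(\tau/2)^d$. The others, called \emph{small}, number at most $(\tau/4)^{d-1}-2$.
\item[(b)] Give one arc to each small bin and at most $(\tau/4)^{d-1}$ arcs to the large bin. Suppose that each arc has length at least $3(2K)^d$, and that the total length in $\beta$ is at least $\mu_\beta$. If this set $\calp$ of arcs is very general among those supported on a general hyperplane $\Pi'$, then $M-\calp$ is not big.
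\end{itemize}
\end{proposition}

\begin{proof}
Let $Y'$ be the normalized blow up of $\cali_\Sigma$ and of the ideal defining $E$. Write $\cali_\Sigma\calo_{Y'}=\calo(-F)$. The divisor $F-E$ is effective. We first show that each of its components $W$ dominates a component of $\Sigma$.

Locally $\cali_\Sigma$ has $d-\rho$ generators. This gives the assertion when $W\not\subset E$. Suppose that $W\subset E$. The function field of $W$ is algebraic over the field generated by the coordinates on $\PP^r$, the ratios of the $f_l^{m\kappa_l}$, and the ratios of the generators of $\cali_\Sigma$. The first of these satisfy $p$ independent linear equations. For $l\in U$, the order of $b_l\ell_l\in\cali_\Sigma$ along $W$ exceeds that of $E$. So either $\ell_l$ or the homogeneous coordinate $f_l^{m\kappa_l}$ vanishes on $W$. Hence
$$\dim W\leq(r-p)+(q-1)-|U|+(d-\rho-1)=d-2,$$
which is absurd. It follows that every $W$ has coefficient $1$ and is birational to a projective bundle over a component of $\Sigma$.

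We now construct a tree of varieties with root $Y'$. On a suitable birational model of each node $X$ of dimension at least $2$ we write $M|_X\sim_\QQ\sum c_iX_i$, and the $X_i$ are the children of $X$. A summand $\beta_0H$ with $\beta_0\geq\tau/2$ is always represented by a general hypersurface of degree $\lfloor\beta_0/3\rfloor$, with coefficient in $[3,6)$.

A node of the \emph{first kind} is a component of an intersection of general members of free linear systems on $Y'$. On it we use
$$M=(\tau-\tau_0)H+(\tau_0H-F)+(F-E),$$
choosing a general member of the free system $|\tau_0H-F|$. The first two summands give children of the first kind. The last gives children of the second kind, with coefficient $1$.

A node of the \emph{second kind} is birational to a component of a general complete intersection in a projective bundle. The base of the bundle is a component of a model, with some of the coordinates $b_l$ fixed at roots of $f_l$, and at least one not fixed. By Bertini's theorem this complete intersection is smooth, and the remaining divisors $f_l=0$ cross normally on it. Here $E$ is the exceptional divisor of the weighted blow up of their intersection. Choose a coordinate $b_l$ that is not fixed, put $G=\deg f_l$, and use
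$$M=(\tau-\kappa_lG)H+\kappa_l\big(\dv\ell^{(1)}+\dots+\dv\ell^{(G)}\big)+(\kappa_l\dv f_l-E),$$
where the $\ell^{(i)}$ are general linear forms on $\PP^r$. The last summand is zero if all other coordinates are fixed. Otherwise it is the strict transform of $\kappa_l\dv f_l$. All children are again of the second kind.

Every coefficient lies in $\{1\}\cup[3,2K]$. If $H$ is not big on a node $X$, then $M|_X$ is pulled back from a variety of smaller dimension. It is then not big and has top self-intersection zero, and we discard $X$. The bins are the remaining curves $\Gamma$ of the tree. If $c_\Gamma$ is the product of the coefficients on the path to $\Gamma$, we put $\mu_\Gamma=c_\Gamma\,M\cdot\Gamma$. Then $\sum\mu_\Gamma=M^d$. The decompositions above also hold on curves, and show that $M\cdot\Gamma\geq\frac\tau2H\cdot\Gamma$.

The large bin is reached by always choosing the summand $(\tau-\tau_0)H$. It satisfies $c_\Gamma H\cdot\Gamma=(\tau-\tau_0)^{d-1}$ and $H\cdot\Gamma\geq(\tau/4)^{d-1}$. Since $E$ is effective on every node, $\sum c_\Gamma H\cdot\Gamma\leq\tau^{d-1}$. So the number of small bins is at most
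$$\tau^{d-1}-(\tau-\tau_0)^{d-1}\leq d\tau_0\tau^{d-2}\leq\tau^{d-1}/4^d.$$
This proves (a).

For (b), place on a node $X$ the arcs of the bins below it, with lengths divided by the product of the coefficients leading to $X$. Take them very general among those supported on the pullback of $\Pi'$. We show by induction on $\dim X$ that $M|_X$ minus these arcs is not big. On a curve $\Gamma$ there are $H\cdot\Gamma$ available supports, which is enough, and the resulting degree is at most zero.

If $\dim X\geq2$, the pullback of $\Pi'$ is irreducible. Move the support of each arc to a very general point of its intersection with the appropriate child $X_i$. By Lemma \ref{lem:collide}(b), or trivially if $c_i=1$, an arc of length $\kappa$ degenerates to a point of type $(c_i,\kappa/c_i)$ as in Lemma \ref{lem:restrict}(i), with any prescribed trace there. Lemma \ref{lem:restrict} completes the induction.
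\end{proof}

\section{Conjecture C for $n\gg r$}

Put
$$R=2r+2,\qquad q_0=2R+4,\qquad d=10R,\qquad K=20^{q_0+1},\qquad k=n-d.$$
The letter $C$ denotes positive constants depending only on $r$, and $n$ is large in terms of $r$. Let $g=g_{n,r,s}$ and let $\tau\in[g-1,g]$ be rational. The symbols $O$ and $o$ refer to $s\to\infty$ with $n$ fixed, and are uniform in $\tau$. Thus
\begin{equation}\label{eq:s}
s=(1+o(1))\,\tau^{n-r}\Big/\binom nr.
\end{equation}
We shall construct tubes of total size $s$ for which $M=\tau H-E$ is not big. They all have size $K$, except for one \emph{leftover} tube with size in $[K,2K)$. We first prescribe their orders on hyperplanes, and choose their types afterwards.

\subsection{The hyperplanes}
Write $\tau=N+2r\alpha$ with $N$ even and $3\leq\alpha<4$. Take an alphabet of $N$ \emph{plain} letters $a$, with $c_a=1$, and $2r$ \emph{starred} letters, with $c_a=\alpha$. Then $\sum c_a=\tau$. Group the letters in pairs $\{a,a'\}$ with $c_a=c_{a'}$. The starred letters and $2r$ of the plain ones are called \emph{reserved}.

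We cut by $k$ hyperplanes in succession. At each step there is one \emph{current} hyperplane for each letter $a$, with coefficient $c_a$, and one of them is \emph{taken}. So a word $w$ of length $j\leq k$ determines a linear space $Y_w$ of dimension $n-j$. New hyperplanes are always very general. The current ones are chosen as follows.
\begin{itemize}
\item At steps $1$, $r+1$ and $R$, all are new.
\item At step $R-1=2r+1$, each letter gets back its hyperplane from step $1$, if this has not been taken. There are at most $r$ other letters. They get distinct untaken hyperplanes that were introduced at step $r+1$ for reserved letters with the same coefficient.
\item At step $R+1$, all are new with one exception. If $a$ was chosen at step $R$, its partner $a'$ keeps its hyperplane, which we call $\Pi'$.
\item At any other step, only the hyperplane just taken is replaced by a new one.
\end{itemize}

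\subsection{The orders}
Before each step we give each tube orders on the current hyperplanes $\Pi_a$, such that
\begin{equation}\label{eq:one}
\sum_ac_av(\Pi_a)=1.
\end{equation}
Once a tube has positive order on a hyperplane, we say that it \emph{lies on} that hyperplane. It keeps its order when the hyperplane ceases to be current. A step is \emph{transversal} for a tube if the tube does not lie on the hyperplane taken. A tube is discarded after $r+1$ transversal steps.

At the outset, give each tube an auxiliary word $\sigma$ of length $R$, distributing these words as evenly as possible. A tube lying on exactly one current hyperplane $\Pi_a$ gets order $1/c_a$ on it. A tube lying on two keeps its orders. A tube lying on none is \emph{put on} one $\Pi_a$, with order $1/c_a$, according to the following rules.
\begin{itemize}
\item[(A)] In the first $R$ steps, a tube other than the leftover one is \emph{fresh} if it has had no transversal step and has not been split. Fresh tubes are distributed in Lemma \ref{lem:balance}. A few of them are instead \emph{split} between two current hyperplanes.
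\item[(B)] In the first $R$ steps, any other tube follows the next unread letter of $\sigma$. There is one exception. In steps $r+1,\dots,2r$, suppose that the tube lies on an untaken hyperplane from the first $r$ steps and has had fewer than $r$ transversal steps. Then a reserved letter is replaced by a fixed unreserved one.
\item[(C)] After step $R$, tubes are spread as evenly as possible over the plain letters other than $a'$. This is done separately for each class of tubes having the same $\sigma$, the same choices under (A), and the same history.
\end{itemize}

We check that a tube lies on two current hyperplanes only if it was split between them, so that \eqref{eq:one} holds. The only other possibility would be at step $R-1$, with one hyperplane from step $1$ and a reserved one from step $r+1$. By (B), such a tube had $r$ transversal steps when it was put on the reserved hyperplane. That hyperplane was not taken, so the tube was discarded.

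Orders never decrease, and a tube lies on at most six untaken hyperplanes. Define $V_w$ by \eqref{eq:V} for $Y=Y_w$. Euler's formula and \eqref{eq:one} give
\begin{equation}\label{eq:sum}
\sum_ac_aV_{wa}=V_w.
\end{equation}
Moreover $V_\emptyset=n!\Lambda_{n,r,s}(\tau)$ is nonpositive and is $o(\tau^n)$.

The leftover tube and the tubes that are split at some word are \emph{exceptional}, and the others are \emph{ordinary}. Each tube stays fresh along only one word, which we denote by $\lambda$.

\begin{lemma}\label{lem:balance}
The fresh tubes can be distributed so that there are $O(\tau^R)$ exceptional tubes and the following hold for all words $w$ of length $j$.
\begin{itemize}
\item[(a)] If $j\leq R$, then $V_w=\tau^{-j}V_\emptyset$.
\item[(b)] If $j\leq R$, the number of tubes with a given $\sigma$ that are fresh after $w$ lies between $C^{-1}s\tau^{-R-j}$ and $Cs\tau^{-R-j}$.
\item[(c)] Let $j\leq k$. At most $Cs\tau^{|I|-j-|J|}$ ordinary tubes have a given set $I$ of transversal steps, $|I|\leq r$, and lie on exactly a given set $J$ of untaken hyperplanes.
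\end{itemize}
\end{lemma}

\begin{proof}
We first deduce (c) from (b). Along $w$, an ordinary tube follows an initial segment of $\lambda$, then an initial segment of $\sigma$, and then rule (C). The replacement in (B) is at most $(4r+1)$-to-one and occurs at most $r$ times. Given $I$ and $J$, the tube is put on $j-|I|+|J|$ known hyperplanes, and there are at most $C$ possibilities for the order and the letters involved. Prescribing a letter costs a factor $C/\tau$ in the first $R$ steps, and $(1+o(1))/\tau$ afterwards. Rounding in (C) is negligible, since $s\tau^{-R-k}\to\infty$. This gives (c).

At most $5\tau$ hyperplanes occur along a word. Summing over $J$ and using \eqref{eq:Phi} and \eqref{eq:s}, we find that the ordinary tubes with a given $I$ contribute at most
\begin{equation}\label{eq:share}
C\binom{n-j}{r-|I|}\binom nr^{-1}\tau^{n-j}
\end{equation}
to the sum in \eqref{eq:V}.

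Now assume (a) and (b) up to length $j<R$, and let $w$ have length $j$. Let $x$ be the number of fresh tubes, and let $x_a$ be the sum of $c_av(\Pi_a)$ over them. Since $\Phi_o$ is affine in each order,
$$V_{wa}=V^0_{wa}-x_a\Psi/c_a.$$
Here $\Psi>0$ does not depend on $a$, and $V^0_{wa}$ is computed as if the step were transversal for all fresh tubes. In $V^0_{wa}$ every ordinary tube has $I\neq\emptyset$, and \eqref{eq:share} for these terms needs (b) only up to length $j$. The exceptional tubes contribute $O(\tau^{R+r})$. Hence
$$|V^0_{wa}-\tau^{n-j-1}|\leq\frac Cn\tau^{n-j-1}.$$

Define $x_a$ by the equation $V_{wa}=V_w/\tau$. By \eqref{eq:sum} we have $\sum c_aV^0_{wa}-x\Psi=V_w$, so $\sum x_a=x$. For large $n$, each $x_a$ is within a factor $2$ of $c_ax/\tau$.

Fix a starred letter $*$. For $a\neq*$, write $x_a$ as an integer plus $8\xi_a$, with $\xi_a\in[1/5,1/3]$. Put that integer number of tubes on $\Pi_a$. Split eight more, with orders $\xi_a/c_a$ on $\Pi_a$ and $(1-\xi_a)/\alpha$ on $\Pi_*$. Put the remaining tubes on $\Pi_*$. Doing this proportionally for each $\sigma$, up to rounding, gives (a) and (b) for length $j+1$.
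\end{proof}

We can now choose the types. A tube gets one entry $\alpha$ for each starred letter of $\lambda$ and of $\sigma$. A split tube also gets the entries $c_a/\xi_a$, $\alpha/(1-\xi_a)$ and $\alpha$, the last being needed if a split order is later raised. All these entries lie in $[3,20]$. A final entry $\theta$, with $20<\theta<2K$, makes up the size. So $q\leq q_0$, and both assumptions preceding \eqref{eq:V} hold for every $Y_w$.

Let $M_w$ be the restriction of $M$ to the strict transform of $Y_w$, for very general tubes conforming to the orders given so far. Giving the orders for the next step is a specialization. After it, by \eqref{eq:one},
\begin{equation}\label{eq:D}
M_w\sim_\QQ\sum_ac_aY_{wa},
\end{equation}
where we write $Y_{wa}$ also for the strict transform.

\subsection{Spare points}
The first $R-1$ steps were arranged so that every word produces many weighted points in general position.

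\begin{lemma}\label{lem:spare}
Let $w$ have length $R-1$ and let $a$ be a letter. At least $C^{-1}s\tau^{-r-2}$ ordinary tubes have the following properties. After $w$ they have had $r$ transversal steps and lie on no untaken hyperplane. At step $R$ they are put on $\Pi_a$. Along $wa$ all their coordinates except the last are used.
\end{lemma}

\begin{proof}
The hyperplane taken at step $R-1$ was introduced, for some letter $y$, at step $1$ or at step $r+1$.

In the first case, take the tubes for which $\lambda$ begins with $y$ and $\sigma$ begins with $w_{r+1}\cdots w_{2r}a$. Their transversal steps are $1,\dots,r$, so the exception in (B) does not apply to them. In the second case, take those for which $\lambda$ begins with $w_1\cdots w_ry$ and $\sigma$ begins with $a$. Their transversal steps are $r+1,\dots,2r$. In both cases require all other letters of $\lambda$ and $\sigma$ to be plain, and count by Lemma \ref{lem:balance}(b).
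\end{proof}

Fix $w$ of length $R-1$, and call these tubes \emph{spare}. By Remark \ref{rem:points}, we may let them cut out on $Y_w$ very general weighted points of types $(c_a,\theta)$, with $\theta\leq K$. For words $u$ extending $w$, define $M'_u$ and $V'_u$ by omitting the spare tubes. Then \eqref{eq:sum} holds for $V'$. By Lemma \ref{lem:balance}(a),
\begin{equation}\label{eq:supply}
V'_{wa}=V_{wa}+\sum\theta\leq\sum\theta,
\end{equation}
where the sum is over the spare tubes put on $\Pi_a$.

\begin{lemma}\label{lem:slack}
There is $\varepsilon=\varepsilon(n,r)>0$ such that $V'_u\geq\varepsilon\tau^d$ for all $u$ of length $k$ extending $w$.
\end{lemma}

\begin{proof}
Let $u$ extend $wa$. The exceptional tubes contribute $O(\tau^{R+r})=o(\tau^d)$.

Suppose first that $\Pi'$ is taken. Every ordinary tube is transversal either at that step or at step $R$. At most $Cn^{r-1}$ sets $I$ have this property. By \eqref{eq:share}, $V'_u\geq(1-C/n)\tau^d$.

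Suppose now that $\Pi'$ is not taken. Then the tubes on $\Pi'$ are eventually discarded. Consider a class of the other ordinary tubes, with $p$ transversal steps in $wa$. By (C), a given set of $i$ further transversal steps occurs for a fraction at most $(1+o(1))\tau^{R-k+i}$ of the class. We have
$$\sum_i\binom{k-R}{i}\binom{d}{r-p-i}=\binom{n-R}{r-p}.$$
So by \eqref{eq:Phi}, the contribution of the class at $u$ is at most $(1+o(1))\tau^{R-k}$ times its contribution at $wa$. Thus $V'_u\geq\tau^{R-k}V'_{wa}-o(\tau^d)$. Finally, $V_{wa}=o(\tau^{n-R})$, so Lemma \ref{lem:spare}, \eqref{eq:s} and \eqref{eq:supply} give $V'_{wa}\geq C^{-1}\binom nr^{-1}\tau^{n-R}$.
\end{proof}

\subsection{The last linear sections}
Let $u$ have length $k$ and extend $w$, so that $Y_u=\PP^d$. Call an ordinary tube \emph{simple} if its $\sigma$ has no starred letter and it has $r$ transversal steps, all strictly between $R$ and $k$. Such a tube lies on no untaken hyperplane, and all its coordinates except the last are used. By Remark \ref{rem:points}, we may let it cut out a very general arc of length $\theta\leq K$. The tubes that are not discarded, spare or simple are called \emph{residual}.

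\begin{lemma}\label{lem:residual}
The residual tubes can be specialized so that they cut out on $Y_u$ a divisor $E$ as in Proposition \ref{prop:bins}. If $\Pi'$ is not taken, it remains general.
\end{lemma}

\begin{proof}
We first count the ordinary residual tubes with $p$ transversal steps and a given set $J$, where $|J|=j\leq6$. If $\sigma$ has no starred letter, there are at most $Cn^{r-1}$ possible sets $I$. For any other $I$, the word $\sigma$ is never read, and requiring it to contain a starred letter costs a factor $O(1/\tau)$. By Lemma \ref{lem:balance}(c) and \eqref{eq:s}, the count is at most
\begin{equation}\label{eq:few}
\frac Cn\,\tau^{d-r+p-j}.
\end{equation}

Let $G=\lfloor\tau/4K\rfloor$. Among the ordinary residual tubes with the same $I$, $J$ and type, let $U$ be the set of used coordinates, and form batches of $G^{q-|U|}$ tubes. For each batch take one standard $\varphi$. Specialize the members of the batch to the translates $b\mapsto\varphi(b+b')$, where $b'$ runs through a grid with $G$ values in each unused coordinate and the value $0$ in the used ones. There remain $O(\tau^{q_0})$ tubes, including the exceptional ones, and each gets a standard scroll of its own. Each scroll meets $Y_u$ in a model of dimension $\rho=r-p+q-|U|$ contained in the hyperplanes of $J$, and $\kappa_l\deg f_l\leq\tau/2$.

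Next we reduce the number of untaken hyperplanes, leaving $\Pi'$ aside. No residual tube lies on $\Pi'$ if it is untaken. Let $T=\lfloor\delta\tau\rfloor$, with $\delta=\delta(r)$ to be chosen. Divide the hyperplanes into $\lfloor T/6\rfloor$ groups of at most $31/\delta$ members. Within a group, take the equations to be $\sum_{i=0}^5(\epsilon\zeta)^ih_i$, with distinct constants $\zeta$ and six general forms $h_i$, and let $\epsilon\to0$. Each $j$-fold intersection, $j\leq6$, tends to a $j$-fold intersection of the at most $T$ general hyperplanes $h_i=0$. Each of these limits arises from at most $(31/\delta)^6$ sets $J$.

By \eqref{eq:few}, the number of models with given $(q,U,p)$ assigned to one such limit is at most
$$\frac Cn\,\delta^{-6}\tau^{d-j-\rho}+O(\tau^{q_0}).$$
Since $d-j-\rho>q_0$, this is at most $T^{d-j-\rho}$ once $n$ is large in terms of $r$ and $\delta$. We may take these models to be general projective copies of a fixed one. All the models are disjoint, because $d-6>2(r+q_0)$.

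The number of possibilities for $(q,U,p,j)$ depends only on $r$. By Lemma \ref{lem:reg} and the subadditivity of regularity recalled before it, the ideal sheaf of the union is $C_0T$-regular, where $C_0$ depends only on $r$. It remains to take $\delta=1/(C_0d4^d)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:tubes}(a) it suffices to show that $M$ is not big, since $\tau$ can be arbitrarily close to $g$. By \eqref{eq:D} and Lemma \ref{lem:restrict} with $\calp=\emptyset$, it suffices to show that $M_w$ is not big for each $w$ of length $R-1$.

\emph{Demands.} For each $u$ of length $k$ extending $w$, Lemma \ref{lem:residual} and Proposition \ref{prop:bins} provide bins. Their total capacity is at most $\tau^d$, and it exceeds the total length of the simple arcs by $V'_u\geq\varepsilon\tau^d$. The simple arcs have bounded length, so we can distribute all of them among the bins and leave room $\mu'_\beta\geq\varepsilon\mu_\beta/2$ in each. Define the \emph{demand} of $\beta$ to be $\mu'_\beta\prod_{i>R}c_{u_i}$. By \eqref{eq:sum}, the demands of the bins of all words extending $wa$ add up to $V'_{wa}$.

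\emph{Meeting the demands.} Fix a pair $\{a,a'\}$ with coefficient $c$, and pool the spare points of both letters. A point of type $(c,\theta)$ counts as a supply of $\theta$. By \eqref{eq:supply}, the total supply is at least the total demand of the bins on the two sides $wa$ and $wa'$. Put $L=3(2K)^n$.

To \emph{complete} a bin $\beta$ against a bin $\beta'$ on the other side, give spare points to $\beta$ until its outstanding demand $A$ lies in $[L,L+K]$. Then merge further spare points, by Lemma \ref{lem:collide}(a), into one point of type $(c,A+B)$ with $B\in[L,L+K]$. This point is \emph{shared}: $A$ counts for $\beta$ and $B$ counts for $\beta'$.

First complete each small bin of $wau'$ against the large bin of $wa'u'$, for all words $u'$ of length $k-R$, and do the same with $a$ and $a'$ interchanged. Each large bin has then received $O(\tau^{d-1})$, while its demand has order $\tau^d$. Now list the large bins, alternating between the two sides, and complete each against the next. The last one receives all remaining spare points. Every demand is met. Each small bin has one shared point, and each large bin has between $1$ and $(\tau/4)^{d-1}$.

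\emph{Restriction.} Apply Lemma \ref{lem:restrict} to $M'_w\sim_\QQ\sum c_aY_{wa}$. Treat the shared points as kind (ii), attached to very general points of $Y_{wa}\cap Y_{wa'}$ with very general coordinates $z$. Specialize the other spare points to kind (i). On $Y_{wa}$, use Lemma \ref{lem:collide}(a) to merge each unshared trace into a shared trace of the same bin. We obtain arcs of length at least $L$, very general among those supported on $\Pi'$.

For any $u$ extending $wa$, let $\calp_u$ consist of the arcs whose bins belong to words extending $u$, with lengths divided by $\prod_{R<i\leq|u|}c_{u_i}$. Take them very general among the arcs of $Y_u$ supported on $\Pi'$. This is no restriction once $\Pi'$ has been taken. It remains to show that $M'_{wa}-\calp_{wa}$ is not big. We show that $M'_u-\calp_u$ is not big, by descending induction on $|u|$.

If $|u|=k$, specialize the residual tubes as in Lemma \ref{lem:residual}, and merge each simple arc into an arc of its bin. If $\Pi'$ was taken, move the supports to a general hyperplane. Proposition \ref{prop:bins}(b) then applies.

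If $|u|<k$, specialize the tubes so that \eqref{eq:D} holds. Move the support of each arc into $Y_{uy}\cap\Pi'$, where $y$ is the next letter of the word of its bin. If $c_y=\alpha$, degenerate the arc by Lemma \ref{lem:collide}(b). In either case we can make it a point of kind (i) with very general trace at that support. Lemma \ref{lem:restrict} gives the inductive step.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) Let $\cali$ be the ideal sheaf of the planes, and let $E$ again be the ordinary exceptional divisor. We use the asymptotic cohomology functions $\hat h^i(D)=\limsup n!\,h^i(mD)/m^n$, which extend continuously to real classes.

For $t\geq m$, the sheaf $(\calo/\cali^m)(t)$ is filtered by line bundles of positive degree on the planes. Hence $H^i(\cali^m(t))=0$ for $i\geq2$, and $H^1(\cali^m(t))$ surjects onto $H^1(\cali^{m'}(t))$ for $m'\leq m$. By the theorem, $\hat h^0(gH-E)=0=(gH-E)^n$, so $\hat h^1(gH-E)=0$. Therefore $\hat h^i(gH-\mu E)=0$ for all $i>0$ and $0\leq\mu\leq1$.

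By \cite{dFKL}, a $\QQ$-divisor $D$ is ample if, for a very ample $A$, one has $\hat h^i(D-\epsilon A)=0$ for all $i>0$ and all small $\epsilon\geq0$. Taking $A$ in the span of $H$ and $E$, we see that $\tau H-E$ is ample for rational $\tau>g$. By the theorem it is not pseudoeffective for $\tau<g$.

(b) The number $g$ is a root of the monic integer polynomial $\tau^n-sP(\tau,1)$. If it is rational, it is an integer and $P(g,1)$ divides $g^n$. Since $P(g,1)\equiv P(0,1)\pmod g$, the integer $P(g,1)$ then divides $P(0,1)^n=\pm\binom{n-1}r^n$. This is impossible for large $s$. A Noetherian symbolic Rees algebra would give a rational Waldschmidt constant.
\end{proof}

The codimension is used most heavily in \eqref{eq:few}, where it makes the residual tubes few. When $n=2r+1$ there is no room even for the first restriction, so that case needs a different argument.

\begin{problem}
Prove Conjecture C for $r\geq2$ and $2r+1\leq n<n_0(r)$, starting with planes in $\PP^5$.
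\end{problem}

\section{Appendix 1: Newton polygons}

The following argument, a valuation at a node followed by compressions, is due to OpenAI \cite{O2,O3}. Compare \cite[Proposition 8.1]{Ito} and \cite[Section 1.5]{LU}. We include it because we need the statement for arcs of rational length.

\begin{proof}[Proof of Lemma \ref{lem:collide}(b)]
Expanding in the other coordinates, we reduce to two variables with weights $v(x)=1/b$ and $v(y)=1/a$, where $3\leq a\leq b$. We claim that, for a very general arc of length $ab$ at the origin, every nonzero polynomial vanishing to order $m$ has weighted degree at least $m$. This suffices: when we contract the arc by the torus action with these weights, the limit of its ideal is spanned by the top weighted forms of its elements.

Fix rational numbers $0<m'<m$. Call a finite dimensional space of holomorphic functions \emph{good} if no nonzero member vanishes to order $m$ on a general arc of length $ab$. This condition is open and independent of coordinates. So a space is good if its space of initial forms, in some coordinates and for some weights, is good.

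Call a polygon $\Delta$ good if the Laurent monomials in any translate of $m'\Delta$ span a good space. This property is invariant under $\mathrm{GL}_2(\mathbb Z)$. A nonzero Laurent polynomial in $y$ with exponents in an interval of length $\ell$ has order at most $\ell$ at $y=1$. Taking initial forms in $y-1$, we see that $\Delta$ is good if its vertical compression is good. Here the compression is obtained by sliding the vertical chords until they start on the horizontal axis. The same holds horizontally.

Put $c=a/3$. Choose $B\in(0,c]$ with $ab-B\in c\mathbb Z$, and put $A=3b-B$. Let $Q$ be the convex quadrilateral with vertices $(0,0)$, $(A,0)$, $(c,c)$, $(0,B)$. The map $(i,j)\mapsto(i-j+B,j)$, followed by a vertical compression, turns $Q$ into the triangle with base $[0,3b]$ and apex $(B,c)$. An integral shear moves the apex to $(ab,c)$. Since $ab\geq3b$, the longest vertical chord now has length $3bc/ab=1$. A vertical and then a horizontal compression give the triangle with vertices $(0,0)$, $(ab,0)$, $(0,1)$. This is good, as the arc along the $x$-axis shows. So $Q$ is good.

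Let $f\neq0$ have weighted degree at most $m'$. The nodal cubic $\psi=xy-x^3-y^3$ has weighted degree $1/c$. Choose analytic coordinates at the node with $\psi=XY$, and give them weights $1/A$ and $1/B$. Write $f=\psi^jh$ with $\psi\nmid h$. Then $\deg h\leq b(m'-j/c)$. By B\'ezout's theorem, the orders of $h$ on the two branches add up to at most $(A+B)(m'-j/c)$. So the initial form of $h$ has weight at most $m'-j/c$, and the initial form of $f$ has its exponents in $m'Q$.

Thus the polynomials of weighted degree at most $m'$ form a good space. This space is translation invariant, so the arc may be taken at the origin. The claim follows.
\end{proof}

\section{Appendix 2: Regularity}

We use the following case of a result of Sidman \cite{Sid}. If the ideal sheaves of disjoint subschemes of $\PP^e$ are $m_i$-regular, then the ideal sheaf of their union is $(\sum m_i)$-regular.

\begin{lemma}\label{lem:reg}
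Let $\Sigma_0\subset\PP^{e-j}$ be a subscheme of dimension $\rho$, where $j\geq0$ and $e-j>2\rho$. There is a constant $C$ with the following property for all $T\geq1$. Take at most $T$ general hyperplanes in $\PP^e$, and in each $j$-fold intersection take at most $T^{e-j-\rho}$ general projective copies of $\Sigma_0$. Then the ideal sheaf of their union is $CT$-regular.
\end{lemma}

\begin{proof}
The copies are disjoint, so it suffices to show that they impose independent conditions in some degree $CT$ with $C$ large.

For $j=0$ we use the stationarity argument, in the form given by Blomenhofer and Casarotti \cite{BC}. Let $V$ be the dual of the space of forms of degree $CT$. General copies of $\Sigma_0$ span subspaces $U_0,U_1,\ldots\subset V$, all of dimension $h\leq C_1(CT)^\rho$, where $C_1$ depends only on $\Sigma_0$. Put $N_i=U_0\cap(U_1+\dots+U_i)$.

If $0\neq N_i=N_{i+1}$, then by symmetry $N_i$ does not change when one of $U_1,\dots,U_i$ is replaced by another general copy. So it depends only on $U_0$. As $U_0$ varies, these subspaces span a nonzero $\mathrm{GL}_{e+1}$-submodule of $V$ contained in $U_1+\dots+U_i$, and hence this sum is $V$. The dimensions of the $N_i$ can increase at most $h$ times. So if $T^{e-\rho}$ copies were dependent, we would have
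$$(T^{e-\rho}+h)h\geq\binom{CT+e}{e}.$$
This fails for large $C$, uniformly in $T$, because $e>2\rho$.

For $j>0$ we induct on $e$. Remove the hyperplanes one at a time by the residual exact sequence, each together with the remaining copies that it contains. The trace on a hyperplane is a disjoint union of two parts. The copies contained in it form a configuration with parameters $(e-1,j-1,\rho)$. The sections of the other copies are absent if $\rho=0$. Otherwise they specialize to a configuration with parameters $(e-1,j,\rho-1)$, made of copies of one general hyperplane section of $\Sigma_0$. The exponent $e-j-\rho$ is the same in both cases. By induction and subadditivity, each trace is $C'T$-regular for a constant $C'$. So the conditions are independent in degree $(C'+1)T$.
\end{proof}

\end{document}
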